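\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Main Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\res}{\mathrm{Res}}
\newcommand{\proj}{\mathrm{Proj}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Solving Polynomial Systems in Small Space]{Solving Degenerate Polynomial Systems in Single Exponential Time and Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whether polynomials of degree $d$ in $n$ unknowns have a common root can be decided in time $d^{O(n)}$ using exponential space, or in polynomial space using much more time. We show that one algorithm can meet both bounds: over $\C$, over $\R$, and (with randomization) over the algebraic closure of a finite field. For a sparse system, however degenerate, we find the dimension of the zero set and a point in every irreducible component, in polynomial space and in time polynomial in the normalized volume of the Newton polytope. Over $\R$ we decide sentences with a fixed number of quantifier blocks in single exponential time, with space polylogarithmic in the time bound. These results rest on an algorithm for the toric resultant that uses no resultant matrix.
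\end{abstract}

\maketitle

\section{Introduction}

Resultants solve polynomial systems of degree $d$ in $n$ unknowns in time $d^{O(n)}$, and toric resultants \cite{GKZ} replace $d^n$ by a volume. Rojas \cite{Roj} adapted toric resultants to degenerate systems, in any characteristic, by a perturbation that extends Canny's \cite{Can90}. His algorithms build a resultant matrix whose order $S$ is in general exponential in $n$. They use $O(nS^2)$ space, or roughly $nS$ in the fastest variants. Memory is thus as serious an obstacle as time.

Polynomial space has long been known to suffice \cite{Can88,Ier,Ren}, but at a high price. The small-space algorithms simulate parallel linear algebra on the same large matrices, and a determinant of order $S$ then costs time $S^{O(\log S)}$. For quadrics one had to choose between time $2^{O(n)}$ with exponential space and time $2^{O(n^2)}$ with polynomial space. Removing this loss for general determinants would solve directed reachability in polynomial time and polylogarithmic space, an old open problem. The time-efficient algorithms of geometric elimination \cite{HMW,JKSS,JS} store objects at least as large as the number of roots; see also \cite{Mat}.

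Recently Andrews, Garg and Schost \cite{AGS} computed the classical resultant by constant-depth circuits of size $d^{\mathrm{poly}(n)}$, placing the Nullstellensatz in the counting hierarchy. Chow forms \cite{AGOS} and the existential theory of the reals \cite{OAI,Mei} followed, and \cite{Mei} also treats a fixed number of quantifier blocks. Such containments give polynomial space, but do not by themselves give time $d^{O(n)}$. To our knowledge the two bounds have not been obtained together before.

We show that no choice between them is necessary. There are two main ingredients.
\begin{enumerate}
\item A form of Newton's method whose output, correct to order $P$, is a polynomial of degree about $P^2$ that can be {\bf evaluated} in very little space (Lemma \ref{lem:newton}). Its coefficients never need to be stored.
\item An explicit degeneration of the toric resultant, with small exponents, all of whose branches start at roots of unity (Lemma \ref{lem:cells}).
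\end{enumerate}

Several ideas are borrowed. Computing a resultant from the power series roots of a homotopy goes back at least to \cite{JKSS}, and we follow \cite{AGS} in combining this with low-depth integer arithmetic. Our homotopy is polyhedral in the sense of \cite{HS}. Updating an approximate inverse along with a root is the Newton--Moser method \cite{Hal}. Saving space by extracting coefficients from values is the theme of \cite{LN}. Our real algorithms use the critical point and cylindrical methods \cite{Ren,Col,BPR}. Lemma \ref{lem:signs} is close in spirit to \cite{AW} and to \cite{Mei}, where real roots are selected by derivative signs and univariate resultants.

Section \ref{sec:sum} states the results and section \ref{sec:ex} gives examples. Section \ref{sec:lift} constructs the degeneration, section \ref{sec:proofs} contains the remaining proofs, and section \ref{sec:cx} discusses the limits of our bounds.

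\section{Summary of Main Results}
\label{sec:sum}

We use Turing machines with read-only input and write-only output, and {\bf space} means work space. Polynomials in $x=(x_1,\ldots,x_n)$ are given as lists of terms, with all numbers in binary. The length of the input is $N$.

Let $A\subset\Z^n_{\geq0}$ be a set of $m$ points containing the origin $\bO$ and the standard basis vectors $\hat e_1,\ldots,\hat e_n$. Let $Q$ be its convex hull and let $V:=n!\,\mathrm{Vol}(Q)$ be its {\bf normalized volume}. If all points of $A$ have coordinate sum at most $d$, then $V\leq d^n$.

\subsection{Points in All Components}

\begin{main}
\label{main:solve}
Let $K$ be $\Q$ or an explicitly given finite field. Let $f_1,\ldots,f_s\in K[x]$ have supports in $A$, and let $\cZ\subseteq\bar K^n$ be their zero set. There is a randomized algorithm, running in time $(NV)^{O(1)}$ and space $N^{O(1)}$, which with probability at least $3/4$ prints $\dim\cZ$ (equal to $-1$ if $\cZ=\emptyset$), a linear form $\lambda$, and polynomials
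\[ h_{e,k}(U,W)=c_{e,k}(W)\prod_{\zeta\in\Gamma_e}\bigl(U-\lambda(\zeta)-W\zeta_k\bigr)^{\mu_e(\zeta)} \]
for $0\leq e\leq n$ and $1\leq k\leq n$, with the following properties:
\begin{enumerate}
\item $\Gamma_e$ is a finite subset of $\cZ$ on which $\lambda$ is injective, $\mu_e\geq1$, and $c_{e,k}\neq0$.
\item $\Gamma_e$ meets every $e$-dimensional irreducible component of $\cZ$. In particular $\Gamma_0$ contains all isolated roots.
\item $\Gamma_e=\emptyset$ for $e>\dim\cZ$.
\end{enumerate}
The coefficients lie in $\Q$, or in an extension of $K$ of degree $N^{O(1)}$.
\end{main}

The output determines the points: the lowest-order part of $h_{e,k}/c_{e,k}$ at $(\lambda(\zeta),0)$ is a constant times a power of $U-\lambda(\zeta)-W\zeta_k$. The time bound has no factor exponential in $n$ apart from $V$.

\subsection{Real Solving}

\begin{main}
\label{main:real}
Fix $\omega\geq1$. Consider a prenex sentence over $\R$ with $\omega$ blocks of like quantifiers, of sizes $n_1,\ldots,n_\omega$, whose matrix is a Boolean formula in the signs of $s$ integer polynomials of degree at most $d$, where $d\geq2$. Put
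\[ T:=N\,(sd)^{n_1\cdots n_\omega}. \]
Then the sentence can be decided deterministically in time $T^{O(1)}$ and space $(\log T)^{O(1)}$. For $\omega=1$, all realizable sign vectors of the polynomials can be listed within these bounds.
\end{main}

The implied constants depend on $\omega$. The time bound has the same shape as Renegar's \cite{Ren}, and $\log T\leq N^{O(1)}$.

\begin{cor}
\label{cor:hn}
Solvability of a system of equations of degree at most $d$ in $n$ unknowns $(d\geq2)$ can be decided simultaneously in time $N^{O(1)}d^{O(n)}$ and space $N^{O(1)}$. This holds deterministically over $\R$ and $\C$, for integer coefficients, and with bounded error over $\bar\F_q$.
\end{cor}

\subsection{The Underlying Resultant Algorithm}

Let $\res=\res_Q$ be the toric resultant of $n+1$ polynomials with supports in $Q\cap\Z^n$. It is an integer polynomial in their coefficients, defined up to sign.

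\begin{main}
\label{main:res}
Given $A$ and $f_0,\ldots,f_n\in\Z[x]$ with supports in $Q$, the integer $\res(f_0,\ldots,f_n)$ can be printed deterministically in time $(NV)^{O(1)}$ and space $(m\log(NV))^{O(1)}$. The choice of sign depends only on $A$.
\end{main}

The supports need only lie in $Q$, not in $A$. Taking $A=\{\bO,\hat e_i,d\hat e_i\mid 1\leq i\leq n\}$ with $d\geq2$, we compute the classical resultant in time polynomial, and space polylogarithmic, in $Nd^n$.

\begin{cor}
\label{cor:par}
Suppose the coefficients of the $f_i$ are integer polynomials of degree at most $\delta$ in $c$ parameters. Then the resultant can be printed in time $T^{O(1)}$ and space $(m\log T)^{O(1)}$, where $T=NV((n+1)V\delta+1)^c$.
\end{cor}

\section{Examples}
\label{sec:ex}

\subsection{A Resultant From Its Branches}
Let $F_0=a+bx$ and $F_1=c+dx$ have coefficients depending on $t$, and write a dot for $\partial/\partial t$. Evaluating $\dot F_0/F_0$ at the root of $F_1$, and $\dot F_1/F_1$ at the root of $F_0$, gives
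\[ \frac{\dot ad-\dot bc}{ad-bc}+\frac{a\dot d-b\dot c}{ad-bc}=\frac{d}{dt}\log(ad-bc). \]
Our algorithm uses the general form (\ref{eq:trace}) of this identity. Each summand involves a single root, so the roots can be visited one at a time.

\subsection{The Dense Case}
For $n$ quadrics we need branches to order $P=2^{\Theta(n)}$, which is too many terms to store. We can instead evaluate a Newton iterate at many values of $t$ and interpolate. The cost is governed by the degree of the iterate. Newton's method with Cramer's rule may multiply this degree by about $n$ at each of $\Theta(n)$ steps, giving $n^{\Theta(n)}$. Lemma \ref{lem:newton} gives $2^{O(n)}$.

\subsection{Which Volume?}
Suppose each $f_i$ is a linear function plus a polynomial of degree $d$ in $x_1\cdots x_n$, a variant of the spikes in \cite{Roj}. Then $V=nd$, while the B\'ezout number of $n$ such equations is $(nd)^n$.

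The mixed volume cannot bound the number of points needed in Main Theorem \ref{main:solve}. The system $(x-1,\,(x-1)(y-2),\,p(y)(z-1))$ has mixed volume $1$, yet each root of $p$ gives a line that is a component of the zero set, and these lines are disjoint. So the corresponding bound in \cite[Main Theorem 1]{Roj} needs a hypothesis on the supports. We do not use that bound.

\section{Small Computations and Small Lifts}
\label{sec:lift}

\begin{dfn}
Given $T$ and $m$, a computation is {\bf small} if it takes time $T^{O(1)}$ and space $(m\log T)^{O(1)}$.
\end{dfn}

We will use two facts constantly.
\begin{itemize}
\item[(S1)] A composition of a bounded number of small computations is small: whenever one stage needs a bit of the previous output, recompute it. So is a loop making $T^{O(1)}$ independent calls to a small computation.
\item[(S2)] Iterated sums and products of integers, division, and conversion from Chinese remainder form to binary can be done in logarithmic space \cite{CDL,HAB}. By Kronecker substitution, so can iterated products of polynomials, interpolation on an integer grid, and truncated exponentials of rational power series. These operations are therefore small whenever the dense results have length $T^{O(1)}$.
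\end{itemize}

Let $X$ be the projective toric variety of $Q\cap\Z^n$. The chart of $X$ where the coordinate $x^{\bO}$ is nonzero is affine $n$-space. We need the following properties of the resultant.
\begin{itemize}
\item[(R1)] $\res$ is homogeneous of degree $V$ in each argument. Over any algebraically closed field it vanishes exactly when its arguments have a common zero on $X$ \cite{GKZ,Roj}.
\item[(R2)] Consequently, if $G$ is an $n$-tuple with $\res(1,G)\neq0$, then $\res(f,G)=\res(1,G)\prod_{j=1}^Vf(\zeta_j)$ for all $f$. Here the $\zeta_j$ are the affine roots of $G$, each listed at least once.
\item[(R3)] Write $A=\{a_1,\ldots,a_m\}$, and suppose the lower hull of the points $(a_j,w_j)\in\Z^{n+1}$ induces a triangulation of $Q$, with exactly $n+1$ of them on each lower facet. Then the resultant of the polynomials $\sum_jc_{ij}\theta^{w_j}x^{a_j}$ has lowest coefficient in $\theta$ equal to
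\[ \pm\prod_\sigma\det(c_{ij})_{0\leq i\leq n,\,a_j\in\sigma}^{\,v(\sigma)}, \]
where $\sigma$ ranges over the $n$-simplices and $v(\sigma)$ is the normalized volume. See \cite{KSZ}, \cite[ch.\ 8]{GKZ}, and \cite{Stu} for the factor $\pm1$.
\end{itemize}

In this section $T=NV$. Order $A$ so that it begins with $\bO,\hat e_1,\ldots,\hat e_n$. Every simplex in $Q$ has normalized volume at most $V$. Hence all coordinates of points of $Q$ are at most $V$. By Cramer's rule, it also follows that an affine function bounded by $c$ on a lattice $n$-simplex in $Q$ is bounded by $(n+1)Vc$ on $Q$.

\begin{lemma}
\label{lem:tri}
A small computation finds weights $w_j\in\{0,\ldots,V\}$ as in (R3), lists the $n$-simplices $\sigma$ of the triangulation, and finds $V$.
\end{lemma}

\noindent{\bf Proof:}
Let $\Pi_k$ be the polyhedron of affine functions $\ell$ on $\R^n$ with $\ell(a_j)\leq w_j$ for $j\leq k$. We keep $\Pi_k$ simple, meaning that exactly $n+1$ inequalities are tight at each vertex. Its vertices then correspond to the $n$-simplices of a triangulation of $\mathrm{Conv}(a_1,\ldots,a_k)$, so there are at most $V$ of them. Reverse search \cite{AF} lists the vertices of a simple polyhedron in polynomial time per vertex and polynomial space, here polynomial in $m\log T$.

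Set $w_1=\cdots=w_{n+1}=0$. Given $\Pi_k$, let $w_{k+1}$ be the least nonnegative integer different from $\ell(a_{k+1})$ for all vertices $\ell$. Then $w_{k+1}\leq V$. The new hyperplane contains no vertex of $\Pi_k$, so $\Pi_{k+1}$ is simple. Finally $V=\sum v(\sigma)$. $\blacksquare$

\medskip

Write $\ell_\sigma$ for the vertex of $\Pi_m$ belonging to $\sigma$. Its values on $\Z^n$ lie in $v(\sigma)^{-1}\Z$, so $w_j-\ell_\sigma(a_j)\geq1/V$ when $a_j$ is not a vertex of $\sigma$. Put
\[ B=4n^2mV^2,\quad \Lambda=BV+nm,\quad M=2(n+1)V\Lambda,\quad L=2(n+1)VM. \]
For $0\leq i\leq n$ define
\[ f_i^*=\sum_{j=1}^mt^{Bw_j+ij}x^{a_j},\qquad F_i=(1-t^M)f_i^*+t^Mf_i, \]
and let $R(t)=\res(F_0,\ldots,F_n)$. Then $\deg R\leq L$, and $R(1)$ is the resultant we want.

\begin{lemma}
\label{lem:cells}
\begin{enumerate}
\item $R(t)=\pm t^\kappa(1+O(t))$, where $\kappa$ and the sign do not depend on the $f_i$.
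\item Let $\sigma$ have volume $v$ and vertices $a_{j_0},\ldots,a_{j_n}$, with $j_0<\cdots<j_n$. Fix $i\in\{0,\ldots,n\}$ and list the other indices as $i_1>\cdots>i_n$. Then there is an explicit $\gamma\in v^{-1}\Z^n$ such that the substitution $t=\tau^v$, $x_k=t^{-\gamma_k}z_k$ gives $F_r=t^{\nu_r}G_r$ for all $r$, where $G_r\in\Z[z,\tau]$ has degree $T^{O(1)}$,
\[ G_{i_k}(z,0)=z^{a_{j_{k-1}}}+z^{a_{j_k}}\quad(1\leq k\leq n), \]
and $G_i(z,0)$ is a monomial with coefficient $1$. For fixed $i$, different $\sigma$ have different $\gamma$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:}
Apply (R3) with $c_{ij}=t^{ij}$ and $\theta=t^B$. Each determinant is a Vandermonde determinant in distinct powers of $t$, so its lowest coefficient is $\pm1$. The product in (R3) has degree at most $V(n+1)nm<B$. Hence $\res(f^*_0,\ldots,f^*_n)$ has lowest coefficient $\pm1$. It has degree at most $M/2$ and is congruent to $R$ modulo $t^M$. This proves (1).

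For (2), let $\psi$ be the affine function with
\[ \psi(a_{j_0})=0,\qquad \psi(a_{j_k})-\psi(a_{j_{k-1}})=i_k(j_k-j_{k-1}). \]
Let $\varphi=B\ell_\sigma+\psi$ and let $\gamma$ be its linear part. On $\sigma$ we have $0\leq\psi\leq nm$ and $0\leq\varphi\leq\Lambda$. So $|\psi|\leq(n+1)Vnm$ and $|\varphi|\leq M/2$ on $Q$. Call $p-\varphi(a)$ the weight of a term $t^px^a$. Up to a common constant, this is its order in $t$ after the substitution.

The term of $f^*_r$ at $a_{j_k}$ has weight $rj_k-\psi(a_{j_k})$. The successive differences of these weights are $(r-i_k)(j_k-j_{k-1})$. Since the $i_k$ decrease, the minimum is attained exactly at $j_{k-1}$ and $j_k$ if $r=i_k$, and at a single vertex if $r=i$. This minimum is at most $rj_0\leq nm$.

All other terms of $f_r^*$ have weight at least $B/V-(n+1)Vnm>nm$. The terms of $t^M(f_r-f_r^*)$ have weight at least $M/2>nm$. This gives the stated form of $G_r$. Finally, $\gamma$ determines the terms of least weight, and hence $\sigma$. $\blacksquare$

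\section{Low Degree Iteration and the Proofs of the Main Theorems}
\label{sec:proofs}

\subsection{Newton's Method Without Storage}

\begin{lemma}
\label{lem:newton}
Let $k$ be a field, $r\geq2$, and $\rho=2r^2+4$. Let $\Psi\in k[y_1,\ldots,y_r,\tau]^r$ have degree at most $r$ in $y$ and at most $\delta\geq1$ in $\tau$, and put $J=\partial\Psi/\partial y$. Suppose $\Psi(y_0,0)=0$ and $J(y_0,0)$ is invertible. Let $y_*\in k[[\tau]]^r$ be the root through $y_0$.

For each $P\geq1$ there is $\hat y\in k[\tau]^r$ with
\[ \hat y\equiv y_*\pmod{\tau^P},\qquad\deg\hat y\leq r\delta(\rho P)^2. \]
For any $\tau_0\in k$, the value $\hat y(\tau_0)$ can be found by storing $r^{O(1)}$ field elements, with $(r\log 2P)^{O(1)}$ field operations and evaluations of $\Psi(\cdot,\tau_0)$ and $J(\cdot,\tau_0)$ over $k[\chi]/(\chi^{2\rho})$.
\end{lemma}

\noindent{\bf Proof:}
For $Z=(y,Y)$, with $Y$ an $r\times r$ matrix, define
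\[ \cN(Z)=\bigl(y',\,2Y-YJ(y')Y\bigr),\qquad y'=y-Y\Psi(y). \]
This polynomial map has degree at most $E=r^2+1$ in $Z$ and at most $r\delta$ in $\tau$. It fixes $Z_*=(y_*,J(y_*)^{-1})$, and direct differentiation shows that its derivative vanishes at $Z_*$. In particular $Z_*$ is its only fixed point congruent to $Z_*$ modulo $\tau$.

Suppose $Z$ has polynomial entries of degree at most $\Delta$, where $\Delta\geq r\delta$, and $Z\equiv Z_*\pmod{\tau^\nu}$, where $\nu\geq1$. Define $D=\sum_{j\geq1}D_j\chi^j$ by
\begin{equation}
\label{eq:lag}
D=\chi\,\bigl(\cN(Z+D)-Z\bigr),
\end{equation}
and put $Z^+=Z+\sum_{j<2\rho}D_j$. Expand $\cN(Z+D)-Z$ in powers of $D$. All its coefficients have degree at most $(E+1)\Delta$ in $\tau$. The constant and linear coefficients are divisible by $\tau^\nu$.

We claim that
\[ \deg D_j\leq j(E+1)\Delta,\qquad \mathrm{ord}_\tau D_j\geq(j+1)\nu/2. \]
This is clear for $D_1$, the constant coefficient. Each term of $D_{j+1}$ is a coefficient times $l\geq1$ entries of earlier $D$'s whose indices sum to $j$. The degree bound follows. The order of such a term is at least $\nu+(j+1)\nu/2$ if $l=1$, and at least $(j+l)\nu/2$ if $l\geq2$. Both are at least $(j+2)\nu/2$, proving the claim.

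So $D$ converges $\tau$-adically at $\chi=1$, and $Z+D(1)$ is a fixed point of $\cN$. It must be $Z_*$. Since $\rho=2(E+1)$, we get
\[ Z^+\equiv Z_*\pmod{\tau^{\rho\nu}},\qquad\deg Z^+\leq\rho^2\Delta. \]
Start from $(y_0,J(y_0,0)^{-1})$, take $\lceil\log_\rho P\rceil$ such steps, and let $\hat y$ be the first component of the result.

Each step is computed by iterating (\ref{eq:lag}) $2\rho$ times modulo $\chi^{2\rho}$. This uses only ring operations, so it commutes with setting $\tau=\tau_0$. $\blacksquare$

\subsection{The Proofs of Main Theorem \ref{main:res} and Corollary \ref{cor:par}}
Let $T=NV$ and keep the notation of section \ref{sec:lift}.

\medskip\noindent{\bf Step 1: A trace formula.}
Fix $i$ and $\sigma$, and let $\alpha$ be a primitive $2v$-th root of unity. In the torus, the equations $G_{i_k}(z,0)=0$ read $z^{a_{j_k}-a_{j_{k-1}}}=-1$. Their exponent matrix has determinant $\pm v$. So they have exactly $v$ solutions $\xi$, all simple, whose coordinates are powers of $\alpha$. Each $\xi$ extends to a power series root $z_\xi(\tau)$ of $(G_r)_{r\neq i}$.

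As $\sigma$ and $\xi$ vary we obtain $\sum v(\sigma)=V$ distinct roots $\zeta$ of $(F_r)_{r\neq i}$ over the field of Puiseux series. Consider $\res$ as a form of degree $V$ in its $i$-th argument $f$, with the other arguments equal to the $F_r$. It is nonzero because $R\neq0$. By (R1) it is divisible by each $f(\zeta)$, so it is a constant times $\prod f(\zeta)$.

Write $t\,\partial_tF_i=t^{\nu_i}\tilde G_i$, with $\tilde G_i\in\Z[z,\tau]$. The chain rule now gives
\begin{equation}
\label{eq:trace}
\frac{tR'(t)}{R(t)}=\sum_{i,\sigma}S_{i,\sigma},\qquad S_{i,\sigma}=\sum_\xi\frac{\tilde G_i(z_\xi(\tau),\tau)}{G_i(z_\xi(\tau),\tau)}.
\end{equation}
The Galois group of $\Q(\alpha)$ permutes the $\xi$, so $S_{i,\sigma}\in\Q[[\tau]]$. We will compute it modulo $\tau^P$, where $P=vL+1$.

\medskip\noindent{\bf Step 2: A system of low degree.}
Introduce unknowns $z_{k,l}$ standing for $z_k^{2^l}$, for $0\leq l\leq\log_2V$, and one more unknown $u$. Using binary expansions, rewrite every monomial in $z$ as a square-free monomial in the $z_{k,l}$. Let $\Psi$ be the system
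\[ z_{k,l+1}=z_{k,l}^2,\qquad G_{i_1}=\cdots=G_{i_n}=0,\qquad uG_i=\tilde G_i. \]
It has $r=O(n\log 2V)$ equations and unknowns $y$, degree at most $r$ in $y$, and degree $T^{O(1)}$ in $\tau$. Each $\xi$ gives a root $y_0$ at $\tau=0$, and $S_{i,\sigma}$ is the sum of the $u$-coordinates of the resulting series.

The Jacobian matrix $J_0$ at $y_0$ has determinant $v$ times a root of unity. Indeed, eliminating the $z_{k,l}$ with $l>0$ leaves, up to sign, the Jacobian determinant of the binomials at $\xi$ times $G_i(\xi,0)$.

\medskip\noindent{\bf Step 3: Sizes.}
Multiplying by $J_0^{-1}$, we can write $\Psi(y_0+y',\tau)=0$ as $y'=\Phi(y',\tau)$. Every monomial of $\Phi$ is divisible by $\tau$ or has degree at least $2$ in $y'$. The coefficients of $\Phi$ lie in $v^{-1}\Z[\alpha]$. Their absolute values sum to at most some $C\geq1$ with $\log C\leq T^{O(1)}$.

Let $y'_k$ be the coefficient of $\tau^k$ in the solution. By induction on $k$, the entries of $v^{2k-1}y'_k$ lie in $\Z[\alpha]$. For $|\tau|\leq(2C)^{-2}$, the map $\Phi$ preserves the polydisc of radius $(2C)^{-1}$. Its iterates from $0$ converge $\tau$-adically to the solution, so Cauchy's estimate gives $|y'_k|\leq(2C)^{2k}$.

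Hence, for $1\leq k<P$, the number $v^{2k}[\tau^k]S_{i,\sigma}$ is an integer with at most $b=T^{O(1)}$ bits.

\medskip\noindent{\bf Step 4: Residues.}
We need $b+1$ primes $p\equiv1\pmod{2v}$ such that $p-1$ exceeds the degree bound of Lemma \ref{lem:newton}. By Linnik's theorem \cite{Lin}, for each prime $\ell$ there is a prime $p\equiv1\pmod{2v\ell}$ with $p\leq(2v\ell)^{O(1)}$. A given $p$ serves at most $\log_2p$ primes $\ell$. So suitable primes exist below $T^{O(1)}$, and they can be found by search.

For such a $p$, map $\alpha$ to an element of order $2v$ in $\F_p$. The matrix $J_0$ remains invertible. The points $\xi$ can be listed from the Smith form of the exponent matrix. For each of them, let $\hat u\in\F_p[\tau]$ be the $u$-coordinate of the polynomial in Lemma \ref{lem:newton}. For $k<P$,
\[ [\tau^k]\hat u=-\sum_{\tau_0\in\F_p^*}\tau_0^{-k}\,\hat u(\tau_0). \]
We evaluate $\Psi$ and its Jacobian by scanning the input one term at a time. So we only ever store a few counters, the current simplex, and $r^{O(1)}$ elements of $\F_p$. Summing over $\xi$, we obtain all residues of the integers in Step 3 by a small computation.

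\medskip\noindent{\bf Step 5: Reconstruction.}
By (S1) and (S2) we recover these integers. Let $s_k$ be the sum over $i$ and $\sigma$ of $[\tau^{v(\sigma)k}]S_{i,\sigma}$. By (\ref{eq:trace}) and Lemma \ref{lem:cells}(1),
\[ \pm t^{-\kappa}R(t)\equiv\exp\Bigl(\sum_{k=1}^Ls_kt^k/k\Bigr)\pmod{t^{L+1}}. \]
The left side is a polynomial of degree at most $L$. So we compute the truncated exponential and add its coefficients. The result is $\pm R(1)$, with a sign independent of the $f_i$. This proves Main Theorem \ref{main:res}.

For Corollary \ref{cor:par}, the resultant has degree at most $(n+1)V\delta$ in each parameter. Evaluate it on an integer grid and interpolate. $\blacksquare$

\subsection{Perturbations and the Proof of Main Theorem \ref{main:solve}}
Let $d\geq2$ bound the degrees of the monomials in $A$. We draw random elements from a set of size $(nd^n)^c$, for a large constant $c$. For finite $K$, we first construct an extension of degree $N^{O(1)}$ containing such a set. All random choices fit in space $N^{O(1)}$.

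Each condition imposed below fails only on a hypersurface of degree $(nd^n)^{O(1)}$ in the elements being chosen, by B\'ezout's inequality \cite{Hei} and (R1). So with high probability all of them hold. Fix $e$ and make the following choices.

\begin{itemize}
\item[(a)] Choose affine-linear equations $l_1,\ldots,l_e$ defining a subspace $\mathcal L$ of codimension $e$. We ask that $\mathcal L$ meet each $e$-dimensional component of $\cZ$ in a finite nonempty set, disjoint from all other components. We also ask that it miss every component of smaller dimension. These conditions follow from the nonvanishing of Chow forms of the components and of their pairwise intersections.
\item[(b)] Choose linear combinations $g_1,\ldots,g_{n-e}$ of the $f_i$. We ask that $g_j$ not vanish identically on any component of $\mathcal L\cap\{g_1=\cdots=g_{j-1}=0\}$ that is not contained in $\cZ$. Then $G=(l_1,\ldots,l_e,g_1,\ldots,g_{n-e})$ has finitely many roots outside $\cZ$. So each $e$-dimensional component of $\cZ$ contains an isolated root of $G$.
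\item[(c)] Choose an $n$-tuple $G^*$ with supports in $A$ and $\res(1,G^*)\neq0$. This is possible because the monomials in $A$ have no common zero on $X$, and $X\cap\{x^{\bO}=0\}$ has dimension $n-1$.
\end{itemize}

Let $S$ be an indeterminate. By (c), $\res(1,G+SG^*)\neq0$. So (R2) applies over the algebraic closure of the valued field $\bar K((S))$, and gives roots $\zeta_1,\ldots,\zeta_V$. Call a root {\bf bounded} if its coordinates have nonnegative valuation. The residue $\bar\zeta_j\in\bar K^n$ of a bounded root is a root of $G$.

Every isolated root $\zeta$ of $G$ is such a residue. Indeed, the $n$ equations $G+SG^*=0$ in $n+1$ unknowns vanish on a curve through $(\zeta,0)$. This curve cannot lie in $S=0$, so a branch of it gives a bounded root with residue $\zeta$.

Let $\Gamma_e$ be the set of residues lying in $\cZ$. It is contained in $\cZ\cap\mathcal L$, and it has properties (2) and (3).

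Now choose a combination $g_0$ of the $f_i$ that is nonzero at all residues outside $\cZ$. Choose a linear form $\lambda$, the same for all $e$, that is injective on the residues and has negative valuation at every unbounded root. With new variables $U,W,Y$, compute
\[ \res\bigl(U-\lambda(x)-Wx_k+Yg_0(x),\ G+SG^*\bigr). \]
By (R2) and Gauss's lemma, its lowest nonzero coefficient in $S$ is a nonzero constant times the product of the initial forms of its $V$ linear factors. A bounded root contributes
\[ U-\lambda(\bar\zeta_j)-W\bar\zeta_{j,k}+Yg_0(\bar\zeta_j). \]
An unbounded root contributes a nonzero polynomial in $W$ and $Y$ alone.

Let $h_{e,k}$ be the leading coefficient in $Y$ of this product. The factors involving $U$ that survive are exactly those with $\bar\zeta_j\in\cZ$. So $h_{e,k}$ has the required form. The dimension of $\cZ$ is the largest $e$ for which $h_{e,1}$ involves $U$, or $-1$ if there is none.

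It remains to check the cost. Over $\Q$ we clear denominators. Over a finite field we lift the coefficients to integer polynomials in at most two field generators, and reduce each output coefficient by Horner's rule. In either case Corollary \ref{cor:par} applies with at most six parameters. Since $m\leq N$ and $\log V\leq N^{O(1)}$, the bounds follow from (S1). $\blacksquare$

\subsection{Signs at the Real Roots of One Polynomial}
From now on $m=O(\log T)$, so a small computation uses space $(\log T)^{O(1)}$. Recall Thom's lemma \cite{BPR}: for a family of real univariate polynomials closed under differentiation, every sign condition defines a connected set.

\begin{lemma}
\label{lem:signs}
Given $h\neq0$ and $h_1,\ldots,h_r$ in $\Z[U]$, of total dense length at most $T$, a small computation lists the sign vectors of $(h_1,\ldots,h_r)$ at the real roots of $h$.
\end{lemma}

\noindent{\bf Proof:}
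Add $h$ and its derivatives to the list, and write $\sigma(\theta)\in\{-1,0,1\}^r$ for the sign vector of the enlarged list at $\theta$. Each real root of $h$ is a simple root of some nonconstant derivative $h_0=h^{(j)}$, $j\geq0$. So it suffices to list $\sigma(\theta)$ for the real roots of odd multiplicity of each $h_0$, and to keep those vectors in which $h$ vanishes. By Thom's lemma, distinct real roots of $h_0$ have distinct sign vectors.

{\bf A parity test.}
Let $c\in\Z^r$ and $a\in\Z$ have entries of absolute value $T^{O(1)}$. We first find the parity of the number of real roots of $h_0$, counted with multiplicity, with $\langle c,\sigma(\theta)\rangle=a$.

By Liouville's inequality, every nonzero $|h_j(\theta)|$ at a root lies in $[2^{-b},2^b]$, for some $b=T^{O(1)}$. Following \cite{New,BRS}, put
\[ \pi(z)=\prod_{l=-b}^b(z-2^l)^{2q},\qquad \varrho(z)=\frac{\pi(-z)-\pi(z)}{\pi(-z)+\pi(z)}. \]
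The function $\varrho$ is odd, and its denominator is positive on $\R$. For $z\in[2^{-b},2^b]$, all the ratios $|z-2^l|/(z+2^l)$ are at most $1$, and one is at most $1/3$. Hence $|\varrho(z)-1|\leq2\cdot9^{-q}$.

Choose the least $q\geq1$ with $2\cdot9^{-q}\sum|c_j|\leq1/4$. At a real root of $h_0$, the function
\[ 2\Bigl(\sum_jc_j\varrho(h_j)-a\Bigr)^2-1 \]
is negative if $\langle c,\sigma\rangle=a$, and positive otherwise. Clear its positive denominators to get $g\in\Z[U]$.

Multiply $h_0$ by a power of $U^2+1$ until its degree $\delta$ is at least $\deg g$. By (R2) and Corollary \ref{cor:par}, with $A=\{0,1,\delta\}$, we can compute
\[ \frac{\res(g+W,h_0)}{\res(1,h_0)}=\prod_{h_0(\theta)=0}(g(\theta)+W). \]
The lowest nonzero coefficient in $W$ is the product of the nonzero $g(\theta)$. Conjugate pairs contribute positive factors, so its sign gives the required parity.

{\bf Hashing.}
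For a prime $p$, let $c_j=3^j\bmod p$. If $\sigma\neq\sigma'$, then $\sum3^j(\sigma_j-\sigma'_j)$ is a nonzero integer with at most $2(r+1)$ prime factors. So $\langle c,\sigma(\theta)\rangle$ separates the real roots of $h_0$ for all but $T^2(r+1)$ primes.

For a separating prime and each $a$ with $|a|\leq rp$, the parity test tells us whether a root of odd multiplicity has $\langle c,\sigma\rangle=a$. If so, testing the three equations
\[ 3\langle c,\sigma\rangle+\sigma_j=3a-1,\quad 3a,\quad 3a+1 \]
reveals $\sigma_j$. Run this procedure for the first $2T^2(r+1)+1$ primes, and keep the vectors produced for a majority of them. $\blacksquare$

\subsection{Critical Points and the First Half of Main Theorem \ref{main:real}}
\label{sub:crit}
We now list the realizable sign vectors of $f_1,\ldots,f_s\in\Z[x]$, with $T=N(sd)^n$. Put $D=4sd+3$ and
\[ \Theta=(1-\eps|x|^2)\prod_j(f_j^2-\eps^2)(f_j^2-\delta^2),\qquad H=\Theta^2-\eta\Bigl(1+\sum_ix_i^{2D}\Bigr). \]
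For $\eta\neq0$, the leading form of $\partial H/\partial x_i$ is a nonzero multiple of $x_i^{2D-1}$. So with $A=\{\bO,\hat e_i,(2D-1)\hat e_i\}$ we have $\res(1,\nabla H)\neq0$ and $V=(sd)^{O(n)}$.

For a sign vector $\sigma$ and $0<\delta<\eps$, define $O_\sigma(\eps,\delta)\subset\R^n$ by
\[ \eps|x|^2<1,\qquad \sigma_jf_j>\eps\ \ (\sigma_j\neq0),\qquad |f_j|<\delta\ \ (\sigma_j=0). \]
Let $C_\sigma(\eps,\delta)$ be the compact set defined by the corresponding weak inequalities. The set $O_\sigma$ is a strict sign condition on the factors $1-\eps|x|^2$, $f_j\pm\eps$, $f_j\pm\delta$ of $\Theta$.

For $\eta>0$, each connected component of $\{H>0\}$ is bounded, contains a local maximum of $H$, and avoids $\{\Theta=0\}$. Therefore:
\begin{itemize}
\item[($*$)] If $x_0\in O_\sigma$ and $H(x_0)>0$, then the component of $O_\sigma$ through $x_0$ contains a critical point of $H$.
\end{itemize}

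We choose $\eps,\delta,\eta$ using the following consequence of the size bounds for quantifier elimination \cite{Ren,BPR}. Let a subset of $\R$ be defined by an existential formula with $n$ quantified variables and $s'$ polynomials of degree at most $d'$ (where $d'\geq2$), with $b$-bit coefficients. Then its nonzero boundary points have absolute value at least $2^{-b(s'd')^{O(n)}}$. We apply this three times, uniformly in $\sigma$.

\begin{enumerate}
\item If $\sigma$ is realizable, then the $\eps>0$ for which some $x$ with sign vector $\sigma$ satisfies $\eps|x|^2<1$ and $\sigma_jf_j>\eps$ (for all $\sigma_j\neq0$) form an interval with left endpoint $0$. Fix $\eps$ in all these intervals.
\item If $\sigma$ is not realizable, then $C_\sigma(\eps,0)=\emptyset$. By compactness, $C_\sigma(\eps,\delta)=\emptyset$ for all small $\delta$. Fix $\delta<\eps$ with this property for all such $\sigma$.
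\item If $O_\sigma\neq\emptyset$, then $H>0$ somewhere on $O_\sigma$ for all small $\eta$. Fix such an $\eta$.
\end{enumerate}
All three numbers can be taken of the form $2^{-b}$, with explicit $b=T^{O(1)}$. By ($*$), $\sigma$ is now realizable if and only if $O_\sigma$ contains a real critical point of $H$. So it suffices to list the signs of the factors $g$ of $\Theta$ at these points.

Let $\lambda_a=\sum_ka^{k-1}x_k$. It is injective on the complex critical points for all but $nV^2$ integers $a$. After clearing denominators, Corollary \ref{cor:par} computes
\[ h=\res(U-\lambda_a,\nabla H),\qquad h_g=\frac{\partial}{\partial W}\res(U-\lambda_a+Wg,\nabla H)\Big|_{W=0}. \]
By (R2), $h_g/h=\sum_jg(\zeta_j)/(U-\lambda_a(\zeta_j))$.

Suppose $\lambda_a$ is injective. Then the real roots $\theta$ of $h$ correspond to the real critical points $\zeta$. If $\theta$ has multiplicity $\mu$, then
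\begin{equation}
\label{eq:rur}
g(\zeta)=h_g^{(\mu-1)}(\theta)\big/h^{(\mu)}(\theta).
\end{equation}
Lemma \ref{lem:signs}, applied to all derivatives of $h$ and the $h_g$, thus gives the signs we need. Do this for $a=1,\ldots,2nV^2+1$, and keep the vectors produced for a majority of these values.

The computation is small by (S1) and (S2). Evaluating the matrix of the sentence on each listed vector proves Main Theorem \ref{main:real} for $\omega=1$. $\blacksquare$

\medskip\noindent{\bf Proof of Corollary \ref{cor:hn}:}
Over $\bar\F_q$, use Main Theorem \ref{main:solve}. Over $\R$, replace the system by the sum of its squares and use the case $\omega=1$ with $s=1$. Over $\C$, first separate real and imaginary parts. Both reductions are small for $T=Nd^n$. $\blacksquare$

\subsection{Concluding the Proof of Main Theorem \ref{main:real}}
We will replace each block of variables by two variables. Call a set {\bf $\cF$-invariant} if every member of the list $\cF$ has constant sign on it. Say that $\cF$ has {\bf size} $\Delta\geq2$ if it has at most $\Delta$ members, all of degree at most $\Delta$. In the next two lemmas $y$ is a tuple of parameters. Their computations are small provided the input length and the dense lengths of all polynomials involved are $T^{O(1)}$.

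\begin{lemma}
\label{lem:proj}
From $\cF\subset\Z[y,z]$ of size $\Delta$, with $z$ a single variable, we can compute $\proj(\cF)\subset\Z[y]$ of size $\Delta^{O(1)}$ with the following property. Over any connected $\proj(\cF)$-invariant set $C$, the cylinder $C\times\R$ is divided into $\cF$-invariant pieces by finitely many disjoint graphs of continuous functions. The pieces are these graphs and the bands they cut out.
\end{lemma}

\noindent{\bf Proof:}
Include all coefficients in $z$ of the members of $\cF$. For each product $p$ of two truncations of members (possibly the same), of positive degree in $z$, include the coefficients in $W$ of the univariate resultant $\res_z(p(z+W),p(z))$. Corollary \ref{cor:par} computes these.

Where the leading coefficient of $p$ is nonzero, this resultant is a nonzero multiple of $\prod_{i,j}(W+\theta_i-\theta_j)$, the $\theta_i$ being the roots of $p$. Its order in $W$ is then the sum of the squares of the root multiplicities.

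On $C$ the degrees of the members are constant, and so are these sums. Splitting a root strictly lowers such a sum. So the distinct complex roots of the nonzero members move continuously, without splitting or merging. A real root stays real, since otherwise it would split into a conjugate pair. The real roots give the required graphs. $\blacksquare$

\begin{lemma}
\label{lem:sample}
From $\cF\subset\Z[y,x]$ of size $\Delta$, with $x=(x_1,\ldots,x_n)$, we can compute $\Delta^{O(n)}$ rational maps $\phi_\iota(y;\eps,\theta)$ to $\R^n$, of degree $\Delta^{O(n)}$, with the following property. For every real $y$ and every connected component $C$ of a sign condition of $\cF(y,\cdot)$, some value $\phi_\iota(y;\eps,\theta)$, with $\eps$ and $\theta$ real, is defined and lies in $C$.
\end{lemma}

\noindent{\bf Proof:}
Form $H$ as in section \ref{sub:crit}, treating $y,\eps,\delta,\eta$ as indeterminates. Let $\cR=\res(u_0+u\cdot x,\nabla H)$. Choose a positive integer $a\leq nV^2+1$, a monomial in $\delta$ and $\eta$, and $\mu\leq V$. Let $h$ and $h_k$ be the coefficients of that monomial in $\cR$ and $\partial\cR/\partial u_k$, after the substitution $u_0+u\cdot x=U-\lambda_a$. They are obtained from $\res(U-\lambda_a+Wx_k,\nabla H)$ by Corollary \ref{cor:par}. Our maps are
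\[ \phi_\iota=\bigl(h_k^{(\mu-1)}(\theta)/h^{(\mu)}(\theta)\bigr)_{1\leq k\leq n}, \]
where $\iota$ ranges over all these choices.

Fix $y$ and a point $x_0\in C$, with sign vector $\sigma$. Take $\eps$ so small that $x_0\in O_\sigma(\eps,\delta)$ for all $0<\delta<\eps$. Let $K_\delta$ be the component of $C_\sigma(\eps,\delta)$ through $x_0$. By ($*$), it contains a critical point of $H$ for all small $\eta>0$.

Let $\cR_1$ be the lowest nonzero coefficient of $\cR$ in $\eta$, at our values of $y$ and $\eps$. Let $\cR_2$ be the lowest nonzero coefficient of $\cR_1$ in $\delta$. Let $\eta\to0$, and then $\delta\to0$ through values where $\cR_1$ is a nonzero form in $(u_0,u)$. Passing to subsequences, the critical points converge to some $x^*\in\bigcap K_\delta$. This intersection is connected, contains $x_0$, and has sign vector $\sigma$. Hence $x^*\in C$.

Splitting into linear forms, and divisibility by a linear form, are preserved under limits of nonzero forms. So $\cR_2$ is a product of $V$ linear forms, one of which is $u_0+u\cdot x^*$. Scale its factors to be $u_0+u\cdot\zeta$ or $u\cdot\zeta$. Choose $a$ so that $\lambda_a$ is injective on the $\zeta$ of the first kind and nonzero on those of the second.

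For the monomial defining $\cR_2$, we then have $h\neq0$, and $h_k/h$ is a constant plus $\sum\zeta_k/(U-\lambda_a(\zeta))$, summed over the factors of the first kind. As in (\ref{eq:rur}), $x^*=\phi_\iota(y;\eps,\lambda_a(x^*))$ for a suitable $\mu$. $\blacksquare$

\medskip

We treat the blocks $x^{(\omega)},\ldots,x^{(1)}$ in that order. Suppose the part of the sentence after the $k$-th block has been replaced by an equivalent formula $\Psi(x^{(1)},\ldots,x^{(k)})$. It has $2(\omega-k)$ quantified real variables and $\omega-k$ quantified indices. Its matrix depends only on the indices and on the signs of a list $\cF$.

Apply Lemma \ref{lem:proj} once for each quantified real variable, innermost first. This gives a list $\cP$ such that the truth value of $\Psi$ is constant on each connected $\cP$-invariant set. Now apply Lemma \ref{lem:sample} to $\cP$, with $x=x^{(k)}$ and $y=(x^{(1)},\ldots,x^{(k-1)})$. For $\mathsf Q\in\{\exists,\forall\}$ we obtain
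\[ \mathsf Qx\ \Psi(y,x)\iff\mathsf Q\iota\ \mathsf Q\eps\ \mathsf Q\theta\ \ \Psi\bigl(y,\phi_\iota(y;\eps,\theta)\bigr), \]
with the quantifiers on the right restricted to where the denominator of $\phi_\iota$ is nonzero. The new list consists of these denominators and the substituted members of $\cF$, each multiplied by an even power of the denominator.

This step raises the size of the list to a power $O(n_k)$. So afterwards the size is $(sd)^{O(n_k\cdots n_\omega)}$, and the polynomials involve $n_1+\cdots+n_{k-1}+O(1)$ variables. They therefore have $T^{O(1)}$ coefficients, as do all intermediate polynomials. There are boundedly many steps, so the whole reduction is small.

We are left with a sentence in $c=2\omega$ real variables $z_1,\ldots,z_c$, numbered in the order of quantification. Let $\cG_c$ be the closure of its list under $\partial/\partial z_c$. Let $\cG_{j-1}$ be the closure of $\proj(\cG_j)$ under $\partial/\partial z_{j-1}$. Call a nonempty sign condition of $\cG_1\cup\cdots\cup\cG_j$ in $\R^j$ a {\bf $j$-cell}.

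By induction, each $j$-cell is connected and projects onto a $(j-1)$-cell. Indeed, it is a union of graphs and bands over a $(j-1)$-cell by Lemma \ref{lem:proj}, and these are consecutive by Thom's lemma.

List the sign vectors of all $c$-cells, using section \ref{sub:crit}. A quantifier over $z_j$ may then be replaced by a quantifier over the listed vectors that agree with the current one on $\cG_1\cup\cdots\cup\cG_{j-1}$. The sentence is now evaluated with a bounded number of pointers into this list and index counters. $\blacksquare$

\section{The Complexity of Solving in Small Space}
\label{sec:cx}

The shape of our time bounds cannot be improved in general. The output of Main Theorem \ref{main:solve} can describe $V$ points. Under the Exponential Time Hypothesis, deciding a system of quadrics requires time $2^{\Omega(n)}$.

The parameter $m$ in Main Theorem \ref{main:res} also has a reason. When $Q$ is the standard simplex, $V=1$ and the resultant is a general determinant of order $m$. Removing $m$ from the space bound would thus put determinants in simultaneous polynomial time and polylogarithmic space. Our results show that the exponentially large determinants of elimination theory escape this difficulty.

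Several questions remain open. We have not optimized the exponents, and recomputation makes them large. For mixed supports, $V$ can be much larger than the mixed volume, and we have not obtained a time bound for the isolated roots in terms of the latter. In positive characteristic our resultant algorithm is deterministic, but our solver is randomized. Finally, Main Theorem \ref{main:real} decides sentences; it does not produce a quantifier-free equivalent of a formula with free variables.

\end{document}
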